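# Equivariant affineness in elliptic cohomology for all compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davies, Linskens and Tokic identified modules over $G$-equivariant topological modular forms with quasi-coherent sheaves on a spectral stack when $G$ is a product of unitary, special unitary and symplectic groups. We prove such an equivalence for every compact Lie group, over every base on which the orders of $\pi_0G$ and of the torsion of $\pi_1G$ are invertible. In particular, it holds integrally for the spin groups and the simply connected exceptional groups. We also prove that the hypothesis is necessary: if it fails, the module category is not the category of quasi-coherent sheaves on any spectral stack.

## 1. Introduction

Let $\mathcal M$ be the moduli stack of oriented elliptic curves and $\mathcal E$ the universal curve. For a compact Lie group $G$, put
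$$\mathcal C_G=\mathrm{Mod}_{\mathrm{TMF}_G}(\mathrm{Sp}_G).$$
An oriented elliptic curve over a spectral stack $M$ is a map $M\to\mathcal M$. The modules over its $G$-equivariant elliptic cohomology form the category
$$\mathcal C_G(M)=\mathcal C_G\otimes_{\mathrm{Mod}_{\mathrm{TMF}}}\mathrm{QCoh}(M)=\mathrm{Mod}_{\mathrm{TMF}_G\otimes_{\mathrm{TMF}}\mathcal O_M}\big(\mathrm{Sp}_G\otimes \mathrm{QCoh}(M)\big).$$

### Previous results

Mathew and Meier [MM] proved that $\mathrm{QCoh}(\mathcal M)\simeq\mathrm{Mod}_{\mathrm{TMF}}$. Greenlees [Gr] gave a sheaf-theoretic model for modules over rational circle-equivariant elliptic cohomology. Konovalov and Prikhodko [KP] identified tempered local systems for a torus with sheaves on a power of the curve. In $K$-theory, Mathew, Naumann and Noel [MNN2] proved affineness for connected groups with torsion-free fundamental group.

The strongest result we know of in the elliptic case is due to Davies, Linskens and Tokic [DLT, Theorems A and B]. For
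$$G=\prod U(n_i)\times\prod SU(n_j)\times\prod Sp(n_k)$$
they prove $\mathcal C_G(M)\simeq\mathrm{QCoh}(\mathcal E_G\times_{\mathcal M}M)$, where the stack $\mathcal E_G$ comes from unpublished work of Gepner and Meier. They leave the spin groups open, raise the question of a suitable stack for groups such as $SO(n)$, and expect the integral theorem to require connectedness.

### New results

Define
$$m(G)=|\pi_0G|\cdot|(\pi_1G)_{\mathrm{tors}}|.$$

**Theorem A.** *Let $G$ be any compact Lie group and $m=m(G)$. There are a spectral stack $\mathfrak E_G$ over $\mathcal M[1/m]$ and a $\mathrm{TMF}$-linear symmetric monoidal equivalence*
$$F_G:\mathcal C_G[1/m]\xrightarrow{\ \simeq\ }\mathrm{QCoh}(\mathfrak E_G)$$
*with the following properties.*

1. *For every $M\to\mathcal M[1/m]$, it induces an equivalence $\mathcal C_G(M)\simeq\mathrm{QCoh}(\mathfrak E_G\times_{\mathcal M}M)$.*
2. *There is a finite locally free surjection $\coprod_S X_S\to\mathfrak E_G$. Here $S$ runs over finitely many abelian subgroups of $G$, and $X_S$ is open and closed in $\mathrm{Hom}(\widehat S,\mathcal E)[1/m]$. If $m=1$, the source is $\mathrm{Hom}(\widehat T,\mathcal E)$ for a maximal torus $T$.*
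3. *The underlying classical stack is algebraic. It is smooth and proper, with finite diagonal, over the moduli stack of elliptic curves over $\mathbb Z[1/m]$.*

**Theorem B.** *Let $G$ be any compact Lie group and $M\to\mathcal M$ any map. If $\mathcal C_G(M)$ is symmetric monoidally equivalent to $\mathrm{QCoh}(Y)$ for some spectral stack $Y$, then $m(G)$ is invertible on $M$.*

**Corollary.** *The symmetric monoidal category $\mathrm{Mod}_{\mathrm{TMF}_G}(\mathrm{Sp}_G)$ is the category of quasi-coherent sheaves on a spectral stack if and only if $G$ is connected and $\pi_1G$ is torsion-free.*

New integral cases include $Spin(n)$ and $Spin^c(n)$ for $n\ge7$, and the simply connected groups $G_2,F_4,E_6,E_7,E_8$. For $SO(n)$ with $n\ge3$, a stack exists exactly when $2$ is invertible. Rationally, one exists for every compact Lie group.

The proofs do not use the unpublished work of Gepner and Meier. Proposition 6.2 shows that, when $m=1$, any stack with the descent properties announced for theirs is equivalent to $\mathfrak E_G$, compatibly with the elliptic homology functors. In particular, Theorem A recovers the theorems of [DLT].

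The idea of descending along the Čech nerve of $\mathbf BT\to\mathbf BG$ is Gepner and Meier's, as reported in [DLT, §3]. For general $G$ we replace $T$ by a two-generator version of Segal's Cartan subgroups [Se]. Theorem B rests on a constraint that power operations impose on Euler characteristics of perfect modules.

## 2. Conventions and quoted results

Categories are $\infty$-categories. A *tensor functor* is a symmetric monoidal colimit-preserving functor between presentable stable categories. Subgroups are closed, $H^\circ$ is the identity component of $H$, and $\widehat H$ is its character group. For a finite $G$-complex $Z$, let $D(Z)$ be the commutative algebra dual to $\Sigma^\infty_+Z$. We use the same symbol for a $G$-spectrum and for the free module on it in $\mathcal C_G$.

Stacks are as in [DLT]: fpqc sheaves on $\mathbb E_\infty$-rings that are small colimits of affines. Colimits of stacks are universal, groupoids are effective, and $\mathrm{QCoh}$ takes colimits to limits.

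The stack $\mathcal M$ has affine diagonal. If $\operatorname{Spec}R\to\mathcal M$ is étale, then $R$ is even and weakly periodic, and $\pi_0R$ is smooth over $\mathbb Z$. Points, divisors and ampleness refer to underlying classical objects. A *vector bundle* is locally a finite sum of copies of $\mathcal O$. On a flat $\mathcal M$-scheme, vector bundles are closed under extensions, because $\mathcal O$ is even.

For abelian $H$, put $\mathcal E_H=\mathrm{Hom}(\widehat H,\mathcal E)$. This is flat and projective over $\mathcal M$. We use three facts about elliptic cohomology.

**(E1)** Global sections give $\mathrm{QCoh}(\mathcal M)\simeq\mathrm{Mod}_{\mathrm{TMF}}$, and $\mathrm{TMF}[1/n]\to\mathrm{TMF}(n)$ is a faithful finite Galois extension [MM, §7]. By [Ma, Theorem 3.38], it follows that $\mathrm{TMF}$ lies in the thick tensor ideal generated by $\mathrm{TMF}(3)$ and $\mathrm{TMF}(4)$. Both rings are affine étale charts of $\mathcal M$.

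**(E2)** The rings $\mathrm{TMF}_G$ underlie a global $\mathbb E_\infty$-ring, obtained by right induction from the one constructed for abelian groups in [GLP]. Thus $\mathcal C_G$ is contravariantly functorial on the global orbit category, and $\mathrm{res}^G_H\mathrm{TMF}_G\simeq\mathrm{TMF}_H$. Also $\mathrm{TMF}_G\simeq F(E\mathcal Ab_+,\mathrm{TMF}_G)$, where $\mathcal Ab$ is the family of abelian subgroups; see [Sch, §4.5].

**(E3)** For tori $T$ there are tensor functors $\mathrm{Sp}_T\to\mathrm{QCoh}(\mathcal E_T)$, natural in $T$, whose right adjoints take $\mathcal O$ to $\mathrm{TMF}_T$. They take the algebra $D(T/H)$ to the pushforward of $\mathcal O_{\mathcal E_H}$, naturally in $T$ and in the orbit [GM, GLP]; see also [LMN, Theorem A]. We write $F_T:\mathcal C_T\to\mathrm{QCoh}(\mathcal E_T)$ for the induced functors.

We also use three standard general facts.

**(F1)** Let $\phi:\mathcal C\to\mathcal D$ be a tensor functor. Suppose both units are compact and $\mathcal C$ is generated by dualizable objects. Then the right adjoint $\phi_*$ preserves colimits and satisfies the projection formula. The functor $\mathrm{Mod}_{\phi_*\mathbf 1}(\mathcal C)\to\mathcal D$ is fully faithful, with image the localizing subcategory generated by $\phi(\mathcal C)$. See [MNN2, §5].

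**(F2)** Suppose $\mathcal C$ has compact unit, and $A$ is a dualizable commutative algebra with $A\otimes-$ conservative. Then $\mathcal C\simeq\mathrm{Tot}\,\mathrm{Mod}_{A^{\otimes\bullet+1}}(\mathcal C)$ [Ma, Proposition 3.22 and Theorem 3.38].

**(F3)** The geometric fixed point functors $\Phi^H$ are jointly conservative tensor functors. The Burnside ring $\pi_0^G\mathbb S$ is spanned by the Euler characteristics $[G/H]$ with $N_G(H)/H$ finite. Its elements are determined by the degrees of their geometric fixed points [LMS, Chapters II and V].

## 3. Cartan subgroups

Call an abelian subgroup $S\subset G$ a *Cartan subgroup* if $\pi_0S$ can be generated by two elements and $C_G(S)^\circ=S^\circ$. The connected group $N_G(S)^\circ$ acts trivially on $\widehat S$, so it equals $S^\circ$. Hence
$$W_S=N_G(S)/S=(G/S)^S$$
is finite. Call a subgroup $K\subset S$ *full* if $KS^\circ=S$.

**Lemma 3.1.**

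1. *There are finitely many conjugacy classes of Cartan subgroups.*
2. *Every abelian $K\subset G$ with $\pi_0K$ generated by two elements is full in some Cartan subgroup.*

*Now let $K$ be full in a Cartan subgroup $S$, and put $C=C_G(K)^\circ$.*

3. *$S^\circ$ is a maximal torus of $C$. Every Cartan subgroup in which $K$ is full is conjugate to $S$, and $K$ is full in every conjugate of $S$ containing it.*
4. *Each component of $(G/S)^K$ is $C$-equivariantly diffeomorphic to $C/S^\circ$. In particular, each component meets $W_S$.*

*Proof.* (1) Embed $G$ in $U(n)$. The action on $U(n)/U(1)^n$ has finitely many conjugacy classes of isotropy groups $H_i$, all abelian. Every abelian subgroup is subconjugate to some $H_i$. A Cartan subgroup contained in $H_i$ must contain $H_i^\circ$, which leaves finitely many possibilities.

(2) Let $T'$ be a maximal torus of $C_G(K)^\circ$. It contains the central torus $K^\circ$. So $KT'$ has identity component $T'$, and its component group is a quotient of $\pi_0K$. Its connected centralizer is $T'$.

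(3) The centralizer of $S^\circ$ in $C$ has identity component $C_G(S)^\circ=S^\circ$, so $S^\circ$ is a maximal torus. Since $S=KS^\circ$, conjugacy of maximal tori gives the second claim. If a conjugate $S'$ of $S$ contains $K$, then $S'^\circ$ is a maximal torus of $C$ by dimension. So the subgroup $KS'^\circ$ of $S'$ is conjugate to $S$, and therefore equals $S'$.

(4) The tangent space to $(G/S)^K$ at any point is the image of $\mathfrak g^K=\mathrm{Lie}(C)$. So the components are the $C$-orbits. The stabilizer $C\cap gSg^{-1}$ of $gS$ is abelian and contains the maximal torus $gS^\circ g^{-1}$ of $C$, so it equals that torus. ∎

**Lemma 3.2.** *If $S$ is a Cartan subgroup, every prime dividing $|\pi_0S|$ divides $m(G)$. In particular, if $m(G)=1$, the Cartan subgroups are the maximal tori.*

*Proof.* Let $H$ be a compact Lie group with $p\nmid|\pi_0H|$, and let $g\in H$ have finite order $n$. We claim that $p\nmid|\pi_0C_H(g)|$ in each of two cases:

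- (a) $p\nmid n$;
- (b) $n$ is a power of $p$, and $\pi_1H$ has no $p$-torsion.

Since $C_H(g)/C_{H^\circ}(g)$ embeds in $\pi_0H$, it suffices to treat $C_{H^\circ}(g)$. The universal cover of $H^\circ$ is $\widetilde H=H'\times\mathbb R^k$, with $H'$ compact and simply connected. Conjugation by $g$ lifts to an automorphism $\sigma$ that preserves both factors and satisfies $\sigma^n=1$.

The fixed group of an automorphism of a compact simply connected Lie group is connected [Bo, Theorem 3.4]. So $\widetilde H^\sigma$ is connected, and $h\mapsto\tilde h^{-1}\sigma(\tilde h)$ induces an injection
$$\pi_0C_{H^\circ}(g)\hookrightarrow H^1(\mathbb Z/n;\pi_1H).$$
The target is killed by $n$, which proves case (a). In case (b) we have $g\in H^\circ$, so the action on $\pi_1H$ is trivial and the target is $\mathrm{Hom}(\mathbb Z/n,\pi_1H)=0$.

Now let $p\nmid m(G)$. Write $S=S^\circ\times\langle x,y\rangle$ with $x,y$ of finite order. Decompose $x=x_px'$ and $y=y_py'$ into $p$-parts and prime-to-$p$ parts. Starting from $G$, take successively the centralizers of $x_p$, $x'$, $y'$ and $S^\circ$, and call the result $H$.

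Then $p\nmid|\pi_0H|$. The first step uses (b), the next two use (a), and the last uses that centralizers of tori in connected groups are connected. Hence $y_p\in H^\circ$, so $y_p$ lies in a torus of $H$. This torus centralizes $S$, so it lies in $S^\circ$. Thus $y_p=1$, and by symmetry $x_p=1$. ∎

## 4. Abelian groups

**Lemma 4.1.** *Let $X$ be flat and projective over $\mathcal M[1/m]$, with a relatively ample line bundle $L$. Then the $L^k$, for $k\in\mathbb Z$, generate $\mathrm{QCoh}(X)$.*

*Proof.* Suppose $\Gamma(X,\mathcal F\otimes L^k)=0$ for all $k$. By (E1), the pushforwards of these sheaves to $\mathcal M[1/m]$ vanish. So we may replace the base by an affine étale chart.

For large $k$, Serre vanishing and the descent spectral sequence show that every section of $\pi_0L^k$ lifts to a map $s:\mathcal O\to L^k$. The nonvanishing loci $X_s$ that are affine cover $X$. For each of them,
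$$\Gamma(X_s,\mathcal F)=\operatorname{colim}_j\Gamma(X,\mathcal F\otimes L^{jk})=0.$$
Hence $\mathcal F=0$. ∎

For a character $\lambda$ of a torus $T$, the functor $F_T$ takes $\mathbb S^0\to\mathbb S^\lambda$ to the canonical section of $\lambda^*\mathcal O_{\mathcal E}(0)$, where $0$ denotes the zero section. For the identity character of $U(1)$, this follows from the cofibre sequence $U(1)_+\to\mathbb S^0\to\mathbb S^\lambda$. The general case follows by naturality.

The next result is the torus case of [DLT]. We include a short proof.

**Proposition 4.2.** *$F_T$ is an equivalence.*

*Proof.* The unit of $\mathrm{QCoh}(\mathcal E_T)$ is compact by (E1), since pushforward to $\mathcal M$ preserves colimits. So $F_T$ is fully faithful by (F1) and (E3). A faithful complex representation $V$ gives an ample line bundle $F_T(\mathbb S^V)$. Now apply Lemma 4.1. ∎

Let $S$ be abelian, and choose an embedding in a torus $\mathbb T$. By (F1), we get a fully faithful tensor functor
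$$\iota:\mathrm{QCoh}(\mathcal E_S)\simeq\mathrm{Mod}_{D(\mathbb T/S)}(\mathcal C_{\mathbb T})\longrightarrow\mathcal C_S,$$
whose image is generated by restrictions from $\mathbb T$. In particular, elements of the Burnside ring of $S$ define functions on $\mathcal E_S$.

Every character $\lambda$ of $S$ extends to $\mathbb T$. Hence $\iota$ takes $\lambda^*\mathcal O(0)$ to $\mathbb S^\lambda$, and takes the structure sheaf of the open set $\{\lambda\ne0\}$ to $\mathbb S^{\infty\lambda}$.

A geometric point $x$ of $\mathcal E_S$ is a homomorphism $x:\widehat S\to E(k)$, for an elliptic curve $E$ over an algebraically closed field $k$. Let $K_x\subset S$ be the annihilator of $\ker x$. Then $x\in\mathcal E_H$ if and only if $K_x\subset H$.

**Lemma 4.3.**

1. *An element $b\in\pi_0^S\mathbb S$ takes the value $\deg\Phi^{K_x}(b)$ at $x$.*
2. *If $\pi_0S$ cannot be generated by two elements, then $\Phi^S\mathrm{TMF}_S=0$.*

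*Proof.* (1) We may take $b=[S/H]$ with $H$ of finite index. If $K_x\subset H$, then $x\in\mathcal E_H$, and $b$ restricts on $H$ to the integer $|S/H|$.

Otherwise, choose a character $\lambda$ that is trivial on $H$ but not on $K_x$. Then $x\in\{\lambda\ne0\}$ and $\mathbb S^{\infty\lambda}\otimes(S/H)_+=0$. Since $b$ factors through $(S/H)_+$, it vanishes near $x$.

(2) The torsion subgroup of $\widehat S$ cannot embed in any $E(k)$. So the open sets $\{\lambda\ne0\}$, for the finitely many nontrivial torsion characters $\lambda$, have empty intersection. If $V$ is the sum of these characters, then $\mathbb S^{\infty V}\otimes\mathrm{TMF}_S=0$. Apply $\Phi^S$ and use $V^S=0$. ∎

Now invert an integer $m$ divisible by all primes dividing $|\pi_0S|$. Let $\epsilon_S$ be the inflation to $S$ of the Burnside idempotent of $\pi_0S$ supported on the whole group. Thus $\Phi^K\epsilon_S$ is $1$ if $K$ is full, and $0$ otherwise.

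The idempotent $\epsilon_S$ cuts out an open and closed substack $X_S\subset\mathcal E_S[1/m]$. By Lemma 4.3(1), its points are those $x$ for which $K_x$ is full. The underlying classical stack of $X_S$ is smooth over that of $\mathcal M[1/m]$, because $|\pi_0S|$ is invertible.

**Proposition 4.4.** *The functor $\iota$ restricts to an equivalence $\mathrm{QCoh}(X_S)\simeq\epsilon_S\mathcal C_S[1/m]$.*

*Proof.* The target is generated by the objects $\epsilon_S(S/K)_+$. By (F3), these vanish unless $K$ is full. If $K$ is full, then $S/K$ is a torus, so $S\to S/K$ extends to $\mathbb T$. The $S$-space $S/K$ is then restricted from $\mathbb T$. ∎

Write $F_S:\mathcal C_S[1/m]\to\mathrm{QCoh}(X_S)$ for projection to the $\epsilon_S$-part followed by $\iota^{-1}$. It has the following properties.

- **(P1)** For a complex representation $V$, the object $F_S(\mathbb S^V)$ is a line bundle. It is ample if $V$ is faithful, since the weights then embed $\mathcal E_S$ in a power of $\mathcal E$.
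- **(P2)** If $K_x\not\subset H$, then $F_SD(S/H)$ vanishes near $x$. This follows from the argument with $\mathbb S^{\infty\lambda}$ in Lemma 4.3.
- **(P3)** If an automorphism of $S$ extends to $\mathbb T$, then $F_S$ intertwines its actions on source and target. This is the naturality in (E3).

## 5. Construction of the stack

Fix $G$, put $m=m(G)$, and let $\mathcal C=\mathcal C_G[1/m]$. By Lemma 3.2, the previous section applies to every Cartan subgroup $S$.

If $S$ is connected, take $\mathbb T=S$. Otherwise, obtain $\mathbb T=U(1)^n$ by diagonalizing $S$ in a faithful representation of $G$. In both cases, each automorphism of $S$ induced by $N_G(S)$ extends to $\mathbb T$. In the second case it permutes the weights, so it extends as a permutation of coordinates.

Define
$$A_S=\mathrm{Coind}_S^G(\epsilon_S\mathbf 1)\in\mathrm{CAlg}(\mathcal C).$$
This is a direct factor of $D(G/S)$, so it is dualizable.

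**Lemma 5.1.**

1. *The functor $F_S\circ\mathrm{res}^G_S$ induces an equivalence $\mathrm{Mod}_{A_S}(\mathcal C)\simeq\mathrm{QCoh}(X_S)$.*
2. *$A_S\otimes A_{S'}=0$ if $S$ and $S'$ are not conjugate.*
3. *$F_S(\mathrm{res}\,A_S)\simeq F_SD(G/S)$.*

*Proof.* (1) Let $V$ be a faithful complex representation of $G$. By (P1) and Lemma 4.1, the images of the $\mathbb S^{kV}$ generate $\mathrm{QCoh}(X_S)$. Apply (F1).

For (2) and (3), we claim that $\Phi^K\mathrm{Coind}_S^GY=0$ whenever $\Phi^HY=0$ for all $H\subset S$ that are $G$-conjugate to $K$. Let $Q$ be the cofibre of $E\mathcal F_{<K+}\to E\mathcal F_{\le K+}$, for the families of groups properly subconjugate and subconjugate to $K$. Its geometric fixed points are $\mathbb S$ at conjugates of $K$ and zero elsewhere. So
$$Q\otimes\mathrm{Coind}\,Y\simeq\mathrm{Coind}(\mathrm{res}\,Q\otimes Y)=0,$$
which proves the claim.

Thus $\Phi^KA_S=0$ unless $K$ is full in a conjugate of $S$. Lemma 3.1(3) now gives (2). The same lemma shows that $\Phi^K\mathrm{Coind}((1-\epsilon_S)\mathbf 1)=0$ for $K$ full in $S$, which gives (3). ∎

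Fix $S$, and abbreviate
$$A=A_S,\qquad X=X_S,\qquad W=W_S,\qquad Z=G/S,\qquad P=F_SD(Z).$$
The inclusion $W=Z^S\subset Z$ induces a map of algebras $\rho:P\to\prod_W\mathcal O_X$.

We recall the equivariant cell structure of a flag manifold $C/T'$. Realize it as the adjoint orbit of a regular element $\xi\in\mathrm{Lie}(T')$, and take the height function of a generic $\eta\in\mathrm{Lie}(T')$. This is a $T'$-invariant Morse function with distinct critical values. Its critical points are the fixed points $w\xi$. The negative space $V_w$ is the sum of the root planes for which $\alpha(\eta)\alpha(w\xi)>0$.

By equivariant Morse theory [Wa], $C/T'$ is built by attaching the discs of the $V_w$. Each $V_w$ admits an invariant complex structure. Each root plane occurs in exactly half of the $V_w$.

**Proposition 5.2.** *$P$ is a vector bundle of rank $|W|$, and extension of scalars along $\rho$ is conservative.*

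*Proof.* Let $x$ be a geometric point of $X$, and put $K=K_x$. The $S$-manifold $Z$ is obtained from $Z^K$ by attaching finitely many cells whose isotropy groups do not contain $K$. By (P2), the map $P\to F_SD(Z^K)$ is an equivalence near $x$.

By Lemma 3.1(4), $Z^K$ is a union of flag manifolds $C/S^\circ$. The group $S$ acts on it through $S/K$, which is a quotient of $S^\circ$. The cell structure above is therefore $S$-equivariant, with one cell for each point of $Z^S=W$. So $F_SD(Z^K)$ is an iterated extension of $|W|$ line bundles $F_S(\mathbb S^{-V_w})$. This proves the first claim.

For the second claim, use Proposition 4.4 and apply $\Phi^K$ for each full $K$. It then suffices to show that extension of scalars along the map of nonequivariant ring spectra $D(Z^K)\to D(W)$ is conservative. Since $Z^K$ is a finite complex, (F1) embeds $D(Z^K)$-modules fully faithfully into local systems on $Z^K$. Extension of scalars becomes evaluation at the points of $W$, and $W$ meets every component. ∎

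Put $\mathcal D^n=\mathrm{Mod}_{A^{\otimes(n+1)}}(\mathcal C)$. Call the $n+1$ structure maps $A\to A^{\otimes(n+1)}$ the *vertices*. By Lemma 5.1, each vertex identifies $\mathcal D^n$ with $\mathrm{Mod}_{P^{\otimes n}}(\mathrm{QCoh}(X))$.

The $w$-component of $\rho$ is induced by the $G$-map
$$G/S\to G/S\times G/S,\qquad gS\mapsto(gS,gwS).$$
Together with (P3), this shows:

**(∗)** *The composites of the two vertex functors $\mathcal D^0\rightrightarrows\mathcal D^1$ with the $w$-component of $\rho^*$ are the identity and the pullback along the automorphism of $X$ induced by $w$.*

A *chart* consists of an étale map $\operatorname{Spec}R\to\mathcal M[1/m]$ and a $W$-stable affine open $U\subset X_R$. Charts cover $X$, because $X_R$ is projective and $W$ is finite. They are closed under fibre products over $X$. Hence $X$ is the colimit of its charts.

For a chart $U$, the sheaf $\mathcal O_U$ is an idempotent algebra in $\mathrm{Mod}_R(\mathcal D^0)=\mathrm{QCoh}(X_R)$. By (∗), its two images in $\mathrm{Mod}_R(\mathcal D^1)$ agree after applying $\rho^*$. Idempotent algebras $e,e'$ agree precisely when $e\to e\otimes e'\leftarrow e'$ are equivalences. Since $\rho^*$ is conservative, the two images themselves agree.

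It follows that all vertices take $\mathcal O_U$ to the same idempotent algebra $e^n_U\in\mathrm{Mod}_R(\mathcal D^n)$. Algebra maps out of an idempotent algebra are unique, up to contractible choice, when they exist. So $e_U^n$ is functorial in both $[n]$ and the chart. Define
$$B^n_U=(e^n_U)^G,\qquad X_n=\operatorname{colim}_U\operatorname{Spec}B^n_U,\qquad\mathfrak E_{G,S}=|X_\bullet|.$$

**Proposition 5.3.** *$X_\bullet$ is a groupoid with $X_0=X$ and $X_1=\operatorname{Spec}_XP$. The map $X\to\mathfrak E_{G,S}$ is finite locally free of degree $|W|$, and*
$$\mathrm{QCoh}(\mathfrak E_{G,S})\simeq\mathrm{Tot}\,\mathcal D^\bullet.$$

*Proof.* Any vertex identifies $B_U^n$ with $\Gamma(U,P^{\otimes n})$, and hence identifies $X_n$ with $\operatorname{Spec}_XP^{\otimes n}$.

Suppose $[n]=I\cup J$ and $I\cap J=\{i\}$. Using the vertex $i$, the map $X_n\to X_I\times_{X_0}X_J$ is the relative spectrum of the equivalence
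$$P^{\otimes(I\setminus i)}\otimes P^{\otimes(J\setminus i)}\to P^{\otimes n}.$$
This is the groupoid condition. Since groupoids are effective, Proposition 5.2 gives the claim about $X\to\mathfrak E_{G,S}$.

Finally, there are functors, natural in $[n]$,
$$\mathcal D^n\longrightarrow\lim_U\mathrm{Mod}_{e^n_U}(\mathcal C)\longleftarrow\lim_U\mathrm{Mod}_{B^n_U}=\mathrm{QCoh}(X_n).$$
The first is an equivalence by descent on $X$. The second is an equivalence because each $U$ is affine. Now totalize. ∎

Set
$$\mathfrak E_G=\coprod_S\mathfrak E_{G,S},$$
where $S$ runs over representatives of the conjugacy classes of Cartan subgroups. The augmentations $\mathcal C\to\mathrm{Tot}\,\mathcal D^\bullet$ define a $\mathrm{TMF}$-linear tensor functor $F_G:\mathcal C\to\mathrm{QCoh}(\mathfrak E_G)$.

## 6. Proof of Theorem A

Property (E2) is a completeness statement. We first strengthen it to a vanishing statement.

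**Proposition 6.1.** *If $K$ is a nonabelian compact Lie group, then $\Phi^K\mathrm{TMF}_K=0$.*

*Proof.* Embed $K$ in $G=U(n)$, and apply Section 5 to $G$. Here $m=1$, the Cartan subgroup is the diagonal torus $T$, and $W=\Sigma_n$ acts on $X=\mathcal E^n$ by permutations.

*Step 1: the classical groupoid.* Fix a chart $U$, and put $b^\bullet=\pi_0B_U^\bullet$, $b=b^0$ and $c=b^W$. Then $\operatorname{Spec}c$ is open in the $n$th symmetric power of a smooth relative curve. So $c\to b$ is finite locally free of rank $n!$ [SGA4, XVII.6.3]. We show that $b^\bullet$ is its Amitsur complex.

Let $\Delta$ be the sum of the diagonal divisors $\{x_i=x_j\}$ for $i<j$. The Morse filtration makes $\rho:b^1\to\prod_Wb$ triangular. Its diagonal entries are induced by the maps $\mathbb S^{-V_w}\to\mathbb S^0$. Each root plane occurs in half of the $V_w$, so $\det\rho$ has divisor $\frac{n!}{2}\Delta$. In particular, $\rho$ is injective.

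By (∗), the two vertex maps $b\to b^1$ therefore agree on $c$. We obtain maps of projective $b$-modules of rank $n!$,
$$b\otimes_cb\xrightarrow{\ u\ }b^1\xrightarrow{\ \rho\ }\prod_Wb,\qquad\rho u(f\otimes g)=(f\cdot wg)_w.$$

Away from $\Delta$ the action is free, so $\rho u$ is an isomorphism there. At a generic point of $\Delta$, the residue characteristic is zero and the inertia group is generated by a transposition. Let $O$ be the strict henselization at that point, with a uniformizer $t$ negated by the transposition. Over $O$, the map $\rho u$ is a product of $n!/2$ copies of
$$O[s]/(s^2-t^2)\to O\times O,\qquad s\mapsto(t,-t),$$
each of which has determinant $-2t$.

So $\det(\rho u)$ also has divisor $\frac{n!}{2}\Delta$. Since $b$ is regular, $\det u$ is a unit, and $u$ is an isomorphism. The groupoid condition and flatness now identify $b^\bullet$ with the Amitsur complex.

*Step 2: nilpotence.* Let $J$ be the cofibre of $(G/T)_+\to\mathbb S^0$, and let $a:\mathbb S^0\to J$ be the induced map. The restriction of $a$ to $T$ is null.

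For each $t$, the cosimplicial module $\pi_t(e_U^\bullet\otimes J)^G$ is a descent datum for $c\to b$. By faithfully flat descent, it has no higher cohomology. Hence
$$\pi_0\mathrm{Tot}(e_U^\bullet\otimes J)^G\longrightarrow\pi_0(e_U^0\otimes J)^G$$
is injective. Writing $e_U$ for the algebra $(e^n_U)_n$ in $\mathrm{Tot}\,\mathcal D^\bullet$, we conclude that $a\otimes e_U$ is null.

The objects $Y\in\mathrm{Tot}\,\mathcal D^\bullet$ for which some $a^{\otimes k}\otimes Y$ is null form a thick tensor ideal. It contains every $e_U$. By Mayer–Vietoris for a finite cover of $X_R$ by charts, it contains $R\otimes_{\mathrm{TMF}}\mathbf 1$ for each affine étale $R$. By (E1), it contains $\mathbf 1$. So some $a^{\otimes k}$ is null in $\mathrm{Tot}\,\mathcal D^\bullet$.

A subgroup of $U(n)$ has a fixed point on $G/T$ exactly when it is abelian. Thus $|(G/T)^{\bullet+1}|=E\mathcal Ab$. Since $J$ is dualizable, (E2) gives
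$$\mathrm{map}_{\mathrm{Tot}\,\mathcal D^\bullet}(\mathbf 1,J^{\otimes k})\simeq\big(J^{\otimes k}\otimes F(E\mathcal Ab_+,\mathrm{TMF}_G)\big)^G\simeq\mathrm{map}_{\mathcal C_G}(\mathbf 1,J^{\otimes k}).$$
So $a^{\otimes k}$ is null in $\mathcal C_G$. But $\Phi^Ka$ is an equivalence, since $(G/T)^K$ is empty. Hence $\Phi^K\mathrm{TMF}_K=0$. ∎

**Proof of Theorem A.** Return to an arbitrary $G$, and let $A'=\prod_SA_S$. This is a dualizable algebra in $\mathcal C$.

Suppose $A'\otimes Y=0$. By Lemma 5.1(1), we have $\epsilon_S\,\mathrm{res}^G_SY=0$ for every $S$. By Lemma 3.1(2), it follows that $\Phi^KY=0$ whenever $K$ is abelian and $\pi_0K$ is generated by two elements.

For every other $K$, the ring $\Phi^K\mathrm{TMF}_K$ is zero, by Lemma 4.3(2) and Proposition 6.1. So its module $\Phi^KY$ is zero too. Thus $Y=0$, and $A'\otimes-$ is conservative.

Now (F2), Lemma 5.1(2) and Proposition 5.3 give
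$$\mathcal C\simeq\mathrm{Tot}\,\mathrm{Mod}_{A'^{\otimes\bullet+1}}(\mathcal C)\simeq\prod_S\mathrm{Tot}\,\mathrm{Mod}_{A_S^{\otimes\bullet+1}}(\mathcal C)\simeq\mathrm{QCoh}(\mathfrak E_G).$$
This composite is $F_G$.

For (1), first let $M=\operatorname{Spec}R$. The map $M\to\mathcal M$ is affine, so by (E1) the two sides are the categories of $R$-modules in $\mathcal C$ and in $\mathrm{QCoh}(\mathfrak E_G)$. In general, write $M$ as a colimit of affines. Both sides take this colimit to a limit. For $\mathcal C_G(M)$, this holds because $\mathcal C_G$ is compactly generated, hence dualizable over $\mathrm{Mod}_{\mathrm{TMF}}$.

Part (2) follows from Proposition 5.3 and Lemma 3.2.

For (3), the underlying classical stack of $\mathfrak E_{G,S}$ is the quotient of $X^\heartsuit$ by the finite locally free groupoid $X_1^\heartsuit$. It is algebraic by Artin's theorem [Stacks, Tag 06FI]. Its relative diagonal is finite, because $X_1^\heartsuit\to X^\heartsuit\times_{\mathcal M^\heartsuit}X^\heartsuit$ is finite. Smoothness and properness descend from the finite locally free cover $X^\heartsuit$. ∎

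The inverse of $F_G$ is the equivariant global sections functor. It takes $\mathcal F$ to the module whose $H$-fixed points are $\Gamma(\mathfrak E_G,\mathcal F\otimes F_GD(G/H))$.

### Comparison with other constructions

**Proposition 6.2.** *Suppose $m(G)=1$, and let $T$ be a maximal torus. Let $Y$ be a stack over $\mathcal M$, equipped with:*

- *an affine effective epimorphism $\pi:\mathcal E_T\to Y$ over $\mathcal M$;*
- *a $\mathrm{TMF}$-linear tensor functor $F:\mathcal C_G\to\mathrm{QCoh}(Y)$;*
- *an equivalence $\pi^*F\simeq F_T\circ\mathrm{res}^G_T$ of such functors, whose mate $FD(G/T)\to\pi_*\mathcal O$ is an equivalence.*

*Then $F$ is an equivalence, and $(Y,F)\simeq(\mathfrak E_G,F_G)$.*

*Proof.* The Čech nerve of $\pi$ is $Y_\bullet=\operatorname{Spec}_YF(A_T)^{\otimes\bullet+1}$. So $F$ induces a cosimplicial functor $\mathcal D^\bullet\to\mathrm{QCoh}(Y_\bullet)$. In degree zero it is the equivalence $F_T$. In higher degrees it is obtained by taking modules over corresponding algebras, so it is again an equivalence. Totalizing and using Theorem A shows that $F$ is an equivalence.

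This functor takes $e_U^n$ to the structure sheaf of the pullback of $U$ to $Y_n$, along any vertex. That pullback is therefore $\operatorname{Spec}B_U^n$, naturally in $[n]$ and $U$. Hence $Y_\bullet\simeq X_\bullet$, compatibly with the functors from $\mathcal C_G$. ∎

These hypotheses are among the properties of the Gepner–Meier stack reported in [DLT, §3]. For the groups treated in [DLT], that stack is a relative scheme. In general, nontrivial stabilizers occur.

**Example 6.3.** Let $G=G_2$, and choose a point $x\in\mathcal E_T$ of characteristic zero with $K_x=T[2]$. Every root is primitive in $\widehat T$, so no root vanishes on $T[2]$. By Lemma 3.1(4), we get $(G/T)^{T[2]}=W$. Thus $\rho$ is an equivalence near $x$, and there $X_\bullet$ is the action groupoid of $W$. The element $-1\in W$ fixes $x$, so $\mathfrak E_{G_2}$ is not a relative scheme.

In particular, $\mathfrak E_{G_2}$ is not affine over the relative scheme $\mathcal E_{U(7)}$. Affineness of the maps induced by all subgroup inclusions is also listed in [DLT, §3.2]. For $G_2\subset U(7)$, it is incompatible with the hypotheses of Proposition 6.2. We have not used it.

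## 7. Proof of Theorem B

Let $T$ be a maximal torus of $G^\circ$, and put $Z=G/T$ and $N=|N_G(T)/T|$. Let $\chi\in\pi_0^G\mathbb S$ be the Euler characteristic of $Z$.

If $H\subset T$, then $T$ acts on $Z^H$ with $N$ fixed points, so $Z^H$ has Euler characteristic $N$. If $H$ lies in no torus, then $Z^H$ is empty. By (F3), $\chi/N$ is a rational idempotent, and
$$\deg\Phi^H(\chi/N)=\begin{cases}1&\text{if $H$ lies in a torus of $G$,}\\0&\text{otherwise.}\end{cases}\tag{7.1}$$

We show that the existence of a stack forces this idempotent to become integral after tensoring with $KU_{(p)}$.

**Proposition 7.1.** *Let $B$ be an $\mathbb E_\infty$-algebra over $KU_{(p)}$, and let $F:\mathrm{Sp}_G\to\mathrm{Mod}_B$ be a tensor functor. There is a unique idempotent in $\pi_0B$ with image $F(\chi)/N$ in $\pi_0B\otimes\mathbb Q$.*

*Proof.* In an $\mathbb E_\infty$-ring, the kernel of the integral Hurewicz map consists of nilpotents [MNN1]. Since $H\mathbb Z\otimes KU$ is rational, all torsion elements of $\pi_0B$ are nilpotent. This gives uniqueness.

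For existence, use the pullback
$$B\simeq B^\wedge_p\times_{B^\wedge_p[1/p]}B[1/p].$$
The set of idempotents is corepresented by the $\mathbb E_\infty$-ring $\mathbb S\times\mathbb S$, so its formation preserves limits. We may therefore assume that $B$ is $p$-complete, hence $K(1)$-local. Write $\Lambda=\pi_0B$ and $z=F(\chi)\in\Lambda$.

We recall the standard description of power operations in this setting [Ho]. One has $\pi_0B^{hC_p}=\Lambda[t]/(t^p-1)$. The total power operation is
$$v\longmapsto\psi(v)-\theta(v)(1+t+\dots+t^{p-1}),$$
where $\theta:\Lambda\to\Lambda$ is a function and $\psi(v)=v^p+p\theta(v)$ is a ring endomorphism. Inverting $t-1$ gives
$$\pi_0B^{tC_p}=\Lambda[1/p]\otimes\mathbb Z[\zeta_p].$$
This ring contains $\Lambda[1/p]$, and in it the total power operation becomes $\psi$.

*Step 1: the cyclic permutation acts trivially.* Let $\mathcal V$ be the Verdier quotient of $\mathrm{Fun}(BC_p,\mathrm{Perf}(B))$ by the thick subcategory generated by induced objects. That subcategory is a tensor ideal. So $\mathcal V$ is symmetric monoidal, and its unit has endomorphism ring $B^{tC_p}$ [NS, §I.3]. In particular, $p$ is invertible in $\mathcal V$.

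The symmetric monoidal functor
$$\mathrm{Perf}(B)\to\mathcal V,\qquad Q\mapsto Q^{\otimes p},$$
is exact. Indeed, the intermediate graded pieces in the $p$th power of a cofibre sequence are induced, as in [NS, Proposition III.1.1].

A generator of $C_p$ defines a natural automorphism $\sigma$ of $Q^{\otimes p}$, with $\sigma^p=1$. It is the identity for $Q=B$. The objects $Q$ for which $\sigma-1$ is nilpotent form a thick subcategory, so they include all perfect modules.

Hence $1+\sigma+\dots+\sigma^{p-1}$ is $p$ plus a nilpotent, and is invertible. Its product with $\sigma-1$ is zero. Therefore $\sigma=1$ on $Q^{\otimes p}$ in $\mathcal V$, for every perfect $Q$.

*Step 2: $\psi(z)=z$ in $\Lambda[1/p]$.* Take $Q=F(\Sigma^\infty_+Z)$. It is dualizable, hence perfect. The trace of the identity of $Q^{\otimes p}$ in $\mathcal V$ is the total power of $z$, namely $\psi(z)$.

The trace of $\sigma$ is the image of the equivariant trace of the cyclic permutation of the $(G\times C_p)$-manifold $Z^p$. This uses the tensor functors
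$$\mathrm{Sp}_{G\times C_p}\to\mathrm{Fun}(BC_p,\mathrm{Sp}_G)\to\mathrm{Fun}(BC_p,\mathrm{Mod}_B).$$
At $H\subset G\times C_p$, the degree of that equivariant trace is the Lefschetz number of $\sigma$ on $(Z^p)^H$. Since $\sigma$ has finite order, this is the Euler characteristic of its fixed set. The fixed set is $Z^{H'}$, where $H'$ is the image of $H$ in $G$.

By (F3), the equivariant trace is the inflation of $\chi$. So $\sigma$ has trace $z$ in $\mathcal V$. Step 1 now gives $\psi(z)=z$.

*Step 3: removing denominators.* Let $\bar\Lambda$ be the image of $\Lambda$ in $\Lambda[1/p]$, and put $e=z/N$. Then $e^2=e$ and $\psi(e)=e$, and $p^ke\in\bar\Lambda$ for some $k$.

If $k\ge1$, apply $\theta$ to a lift of $p^ke$. This shows that
$$\frac{p^ke-p^{kp}e}{p}=p^{k-1}\big(1-p^{k(p-1)}\big)e$$
lies in $\bar\Lambda$. The factor in parentheses is a unit of $\mathbb Z_{(p)}$, so $p^{k-1}e\in\bar\Lambda$. By induction, $e\in\bar\Lambda$. The kernel of $\Lambda\to\bar\Lambda$ is a nil ideal, so $e$ lifts to an idempotent of $\Lambda$. ∎

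**Proof of Theorem B.** Suppose $\mathcal C_G(M)\simeq\mathrm{QCoh}(Y)$, and suppose that a prime $p\mid m(G)$ is not invertible on $M$.

*Step 1: a global idempotent.* Write $Y$ as a colimit of affines. Then
$$\mathcal C':=\mathrm{Mod}_{KU_{(p)}}(\mathcal C_G(M))\simeq\lim_i\mathrm{Mod}_{B_i}$$
for a diagram of $KU_{(p)}$-algebras $B_i$. Proposition 7.1 gives an idempotent in each $\pi_0B_i$. By uniqueness these are compatible, so they define an idempotent $e$ of $\lim_iB_i=\mathrm{End}_{\mathcal C'}(\mathbf 1)$.

On $\mathbf 1\otimes\mathbb Q$ we have $e=\chi/N$. Indeed, the retracts cut out by $e(1-\chi/N)$ and $(1-e)\chi/N$ vanish in every $\mathrm{Mod}_{B_i}$, so they vanish in $\mathcal C'$.

*Step 2: a nontoral subgroup.* There is a finite abelian $p$-subgroup $K=\langle g,h\rangle$ of $G$ that lies in no torus, with $h\in G^\circ$.

If $p$ divides $|\pi_0G|$, take $h=1$ and take $g\notin G^\circ$ of $p$-power order. Such a $g$ exists in the closed subgroup generated by a lift of an element of order $p$ in $\pi_0G$.

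Otherwise $\pi_1G$ has $p$-torsion. By a theorem of Borel, $G^\circ$ then contains a subgroup $(\mathbb Z/p)^2$ that lies in no torus; see [Bo, §3] and [St, Theorem 2.27].

*Step 3: an ordinary elliptic curve.* Choose $\operatorname{Spec}R\to M$ with $R/p\ne0$. As a $\mathrm{TMF}_{(p)}$-module, $R_{(p)}$ is $L_2$-local. So $L_{K(1)}R$ or $L_{K(2)}R$ is nonzero. A $K(1)$-acyclic $\mathbb E_\infty$-ring is $K(2)$-acyclic [Ha], so $L_{K(1)}R\ne0$.

Every nonzero $K(1)$-local $\mathbb E_\infty$-ring maps to a height one Lubin–Tate theory over an algebraically closed field [BSY]. Applying this to $L_{K(1)}(R\otimes KU)$ gives such a theory $R'$, with $\pi_0R'=W(k)$, receiving maps from $R$ and $KU$. The underlying elliptic curve $E$ over $W(k)$ has ordinary reduction, because it is oriented.

Apply the tensor functor $\mathcal C'\to\mathcal C_K(\operatorname{Spec}R')$. The unit of the target is compact. By Section 4, its endomorphism ring has $\pi_0$ equal to the ring of functions on the finite flat $W(k)$-scheme $\mathrm{Hom}(\widehat K,E)$. So $e$ gives an idempotent function on this scheme that equals $\chi/N$ on the generic fibre.

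*Step 4: the contradiction.* Let $q$ be a power of $p$ that kills $K$, and let $L$ be an algebraic closure of $W(k)[1/p]$. Choose a basis $u,v$ of $E[q](L)\cong(\mathbb Z/q)^2$ such that $u$ generates the kernel of reduction. Regard $g$ and $h$ as homomorphisms $\widehat K\to\mathbb Z/q$. Define two $L$-points of $\mathrm{Hom}(\widehat K,E)$ by
$$x(\lambda)=g(\lambda)u+h(\lambda)v,\qquad x'(\lambda)=h(\lambda)v.$$
They have the same reduction, so the idempotent $e$ takes the same value at both.

On the other hand, $K_x=K$ lies in no torus, while $K_{x'}=\langle h\rangle$ lies in a torus. By Lemma 4.3(1) and (7.1), we get $e(x)=0$ and $e(x')=1$. This is a contradiction. ∎

## References

- **[Bo]** A. Borel, *Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes*, Tôhoku Math. J. 13 (1961).
- **[BSY]** R. Burklund, T. Schlank, A. Yuan, *The chromatic Nullstellensatz*, arXiv:2207.09929.
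- **[DLT]** J. M. Davies, S. Linskens, L. Tokic, *On equivariant affineness in elliptic cohomology*, arXiv preprint, October 2026.
- **[GLP]** D. Gepner, S. Linskens, L. Pol, *Global 2-rings and genuine refinements*, arXiv:2407.05124.
- **[GM]** D. Gepner, L. Meier, *On equivariant topological modular forms*, Compositio Math. 159 (2023).
- **[Gr]** J. P. C. Greenlees, *Rational $S^1$-equivariant elliptic cohomology*, Topology 44 (2005).
- **[Ha]** J. Hahn, *On the Bousfield classes of $H_\infty$-ring spectra*, arXiv:1612.04386.
- **[Ho]** M. J. Hopkins, *$K(1)$-local $E_\infty$-ring spectra*, in *Topological Modular Forms*, AMS, 2014.
- **[KP]** N. Konovalov, A. Prikhodko, *Local coefficients for genuine equivariant cohomology I*, arXiv:2609.23749.
- **[LMN]** S. Linskens, L. Meier, F. Neugebauer, *Classifying equivariant cohomology theories via spectral algebraic geometry*, arXiv:2612.04143.
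- **[LMS]** L. G. Lewis, J. P. May, M. Steinberger, *Equivariant Stable Homotopy Theory*, Lecture Notes in Math. 1213, 1986.
- **[Ma]** A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).
- **[MM]** A. Mathew, L. Meier, *Affineness and chromatic homotopy theory*, J. Topol. 8 (2015).
- **[MNN1]** A. Mathew, N. Naumann, J. Noel, *On a nilpotence conjecture of J. P. May*, J. Topol. 8 (2015).
- **[MNN2]** A. Mathew, N. Naumann, J. Noel, *Nilpotence and descent in equivariant stable homotopy theory*, Adv. Math. 305 (2017).
- **[NS]** T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- **[Sch]** S. Schwede, *Global Homotopy Theory*, Cambridge University Press, 2018.
- **[Se]** G. Segal, *The representation ring of a compact Lie group*, Publ. Math. IHÉS 34 (1968).
- **[SGA4]** M. Artin, A. Grothendieck, J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*, tome 3, Lecture Notes in Math. 305, 1973.
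- **[St]** R. Steinberg, *Torsion in reductive groups*, Adv. Math. 15 (1975).
- **[Stacks]** *The Stacks Project*.
- **[Wa]** A. Wasserman, *Equivariant differential topology*, Topology 8 (1969).
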